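\documentclass[a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amsthm,amssymb,enumerate,microtype}
\usepackage[margin=25mm]{geometry}
\usepackage{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem*{theorem*}{Theorem}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{convention}[proposition]{Convention}
\newtheorem*{claim}{Claim}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\RP}{\mathbb{R}P}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Sq}{Sq}
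\DeclareMathOperator{\SW}{SW}
\DeclareMathOperator{\BO}{BO}
\DeclareMathOperator{\BTop}{BTop}
\DeclareMathOperator{\BSpin}{BSpin}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Top}{Top}

\title{Every $3$-manifold has exotic fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Two compact, smooth $4$-manifolds with boundary $Y$ are \emph{exotic fillings} of $Y$ if they are homeomorphic but not diffeomorphic. They are \emph{stably exotic} if this persists after adding any number of copies of $S^2\times S^2$. We prove that a closed $3$-manifold has stably exotic fillings if and only if it contains no two-sided projective plane. We also prove that every closed $3$-manifold has exotic fillings, and that every orientable one bounds an orientable $4$-manifold with infinitely many smooth structures. No condition is placed on the behaviour of diffeomorphisms on the boundary.
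\end{abstract}

\maketitle

\section{Introduction}

A \emph{filling} of a closed, connected $3$-manifold $Y$ is a compact, connected, smooth $4$-manifold with boundary $Y$. Homeomorphic fillings $X$ and $X'$ are \emph{exotic} if they are not diffeomorphic. They are \emph{stably exotic} if there is no $k\geq 0$ for which $X\#k(S^2\times S^2)$ and $X'\#k(S^2\times S^2)$ are diffeomorphic. A diffeomorphism is allowed to restrict to any self-diffeomorphism of $Y$, so these are \emph{absolute} notions in the terminology of Akbulut--Ruberman \cite{AR}.

Does every closed, orientable $3$-manifold have orientable exotic fillings? This question comes from the work of Yasui \cite{Yas} and Etnyre--Min--Mukherjee \cite{EMM}; see also the problem list \cite{K3}. Yasui treated Stein fillable $3$-manifolds, and the following is one of several later criteria.

\begin{theorem*}[Etnyre--Min--Mukherjee \cite{EMM}]
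Suppose that $Y$ carries a contact structure that is weakly fillable or has nonzero Heegaard Floer invariant. Then $Y$ bounds a simply connected $4$-manifold with infinitely many smooth structures.
\end{theorem*}

The usual way to distinguish such fillings is to complete them to closed manifolds with nonzero gauge theoretic invariants. This is a difficulty for general $Y$, since Daemi--Lidman--Miller Eismeier \cite{DLM} found $3$-manifolds that embed in no closed symplectic $4$-manifold.

Stably exotic fillings are nonorientable, by a theorem of Gompf \cite{Gom84}. In the closed case, Kreck \cite{Kre84} found stably exotic pairs of the form $X\#K3$ and $X\#11(S^2\times S^2)$. Kasprowski and Powell \cite{KP} then studied how this phenomenon depends on the normal $1$-type $(\pi,w_1,w_2)$. They showed that the first differential in the James spectral sequence that can kill the class of $K3$ is dual to $w_1^3+w_1w_2$. The problem of deciding which $3$-manifolds have stably exotic fillings was taken up by Kasprowski, Orson, Powell, and Ray \cite{KOPR}. Our first theorem solves it.

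\begin{thmx}\label{thm:A}
A closed, connected $3$-manifold has stably exotic fillings if and only if it contains no two-sided $\RP^2$.
\end{thmx}

To the best of our knowledge, \cite{KOPR} contains the obstruction coming from $\RP^2$, together with existence results for orientable $3$-manifolds and for certain nonorientable families. We claim no novelty for those parts, although we prove them along with the rest. The new assertion is that there is no other obstruction.

\begin{remark}
Let $F$ be a closed surface of odd, negative Euler characteristic. Then $F\times S^1$ has stably exotic fillings by Theorem~\ref{thm:A}. None of its fillings has a tangential $\mathrm{Pin}^+$ structure, because $w_2(TF)\neq0$. So the $\mathrm{Pin}^+$ bordism invariant that detects Kreck's examples is not available for them.
\end{remark}

The manifolds that we build to prove Theorem~\ref{thm:A} also answer the unstable question.

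\begin{thmx}\label{thm:B}
Let $Y$ be a closed, connected $3$-manifold.
\begin{enumerate}[(i)]
\item\label{it:B1} If $Y$ is orientable, then it has infinitely many orientable fillings that are pairwise homeomorphic and pairwise nondiffeomorphic.
\item\label{it:B2} Whether or not it is orientable, $Y$ has a pair of exotic fillings.
\end{enumerate}
\end{thmx}

For example, $\RP^2\times S^1$ has exotic fillings but no stably exotic ones.

\begin{remark}
The homeomorphisms in all our examples are the identity on $Y$. The fillings have infinite fundamental groups, and the proofs depend on this. We do not decide whether every orientable $3$-manifold has simply connected exotic fillings.
\end{remark}

\subsection{The strategy}

The idea that we take from \cite{KP} is to regard the normal $1$-type as a variable, and to choose it so that no differential can hit $[K3]$. By their computation it is enough that $\pi$ has cohomological dimension at most three and that $w_1^3=w_1w_2$. We observe that both conditions hold for every aspherical $4$-manifold with nonempty boundary, the second being a Wu relation. Relative hyperbolisation \cite{Gro,DJ,DJW} provides such a filling for each aspherical $3$-manifold.

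It remains to allow reducible $3$-manifolds, and to prevent a diffeomorphism from absorbing $K3$ by acting nontrivially on the boundary or on the normal $1$-type. For this we enlarge the fundamental group so that its automorphisms act trivially on the original group, up to conjugation. We then examine the prime summands of $Y$ one at a time.

For Theorem~\ref{thm:B} we insert a simply connected exotic piece into a hyperbolised filling. We never embed $Y$ in a closed manifold. Instead we lift surfaces to the universal cover, where the boundary consists of copies of $\wt Y$, whose compact subsets embed in $S^3$. The idea of bounding genus in a cover that is an infinite boundary connected sum is due to Davis--Hayden--Huang--Ruberman--Sunukjian \cite{DHHRS}, who used it to construct exotic closed aspherical $4$-manifolds.

\begin{convention}
We pass freely between the PL and smooth categories in dimensions at most four, and we use the geometrisation theorem for $3$-manifolds. A tilde denotes a universal cover. A $3$-manifold is \emph{irreducible} if every embedded $2$-sphere in it bounds a ball.
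\end{convention}

\subsection*{Organisation of the paper}
Section~\ref{sec:surgery} collects the facts we need about the class of $K3$, and Section~\ref{sec:hyp} introduces hyperbolised fillings. The obstruction in Theorem~\ref{thm:A} is proved in Section~\ref{sec:RP2}. Section~\ref{sec:control} contains two lemmas that control diffeomorphisms, and we use them in Section~\ref{sec:A} to complete the proof of Theorem~\ref{thm:A}. Section~\ref{sec:B} proves Theorem~\ref{thm:B} and depends only on Section~\ref{sec:hyp}.

\section{Modified surgery and the class of \texorpdfstring{$K3$}{K3}}\label{sec:surgery}

Let $K$ be a connected CW complex with classes $w_i\in H^i(K;\Z/2)$ for $i=1,2$. Let $\xi\colon B\to\BO$ be the homotopy pullback of
\[(w_1,w_2)\colon K\longrightarrow K(\Z/2,1)\times K(\Z/2,2)\]
along the first two universal Stiefel--Whitney classes. Using $\BTop$ instead gives a fibration $\xi^{\Top}$. A \emph{$\xi$-structure} on a manifold $M$ is a lift to $B$ of its stable normal bundle $\nu_M$. It has an \emph{underlying map} $M\to K$. The fibre of $B\to K$ is $\BSpin$, which gives a homomorphism of bordism groups
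\[\iota\colon\Z\cong\Omega_4^{\Spin}\longrightarrow\Omega_4(\xi),\qquad 1\longmapsto[K3].\]

If $X$ is a compact $4$-manifold with fundamental group $\pi$ and $\wt X$ is spin, then $w_1(\nu_X)$ and $w_2(\nu_X)$ come from unique classes $w_1,w_2$ on $K=B\pi$. The triple $(\pi,w_1,w_2)$, or the associated fibration $\xi$, is the \emph{normal $1$-type} of $X$.

\begin{theorem}[Kasprowski--Powell {\cite[Proposition~4.1, Theorem~5.1, and their proofs]{KP}}]\label{thm:KP}
Let $K=B\pi$ with $\pi$ finitely presented, and suppose that $w_1\neq0$.
\begin{enumerate}[(i)]
\item\label{it:KP1} We have $2[K3]=0$, and $[K3]$ generates the kernel of $\Omega_4(\xi)\to\Omega_4(\xi^{\Top})$.
\item\label{it:KP2} If $w_1^3\neq w_1w_2$, then $[K3]=0$.
\item\label{it:KP3} If $w_1^3=w_1w_2$ and $\pi$ has cohomological dimension at most three, then $[K3]\neq0$.
\end{enumerate}
\end{theorem}

\begin{remark}\label{rem:twist}
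The map $B\to K\times\BO$ is a principal fibration with fibre $\Z/2\times K(\Z/2,1)$. Hence two $\xi$-structures on $M$ with homotopic underlying maps differ, up to homotopy, by an element
\[(\varepsilon,y)\in H^0(M;\Z/2)\times H^1(M;\Z/2).\]
An element of $H^0(K;\Z/2)\times H^1(K;\Z/2)$ acts on all $\xi$-manifolds and $\xi$-bordisms at once. When $w_1=0$ we represent it by the constant map. A $\xi$-structure then determines an orientation, and $(\varepsilon,y)$ preserves this orientation exactly when $\varepsilon=0$. In this case the signature shows that $\iota$ is injective.
\end{remark}

\begin{lemma}\label{lem:wedge}
Suppose that $K=\bigvee_\lambda K_\lambda$ is a finite wedge. Write $\xi_\lambda$ and $\iota_\lambda$ for the fibration and homomorphism obtained by restricting to $K_\lambda$.
\begin{enumerate}[(i)]
\item\label{it:w1} If the images of classes $x_\lambda\in\Omega_4(\xi_\lambda)$ add up to an element of $\im\iota$, then $x_\lambda\in\im\iota_\lambda$ for every $\lambda$.
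\item\label{it:w2} The kernel of $\iota$ is the sum of the kernels of the $\iota_\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
The space $B$ is the union of the spaces $B_\lambda$ along the fibre $\BSpin$ over the wedge point. So the cofibre of the map of Thom spectra $\mathrm{MSpin}\to M\xi$ is the wedge of the cofibres of the maps $\mathrm{MSpin}\to M\xi_\lambda$. Both statements follow by comparing the long exact sequences of homotopy groups, using $\pi_4$ of the cofibres for \eqref{it:w1} and $\pi_5$ for \eqref{it:w2}.
\end{proof}

The next proposition is the reason for using aspherical fillings.

\begin{proposition}\label{prop:aspherical}
Let $X$ be a compact, aspherical, nonorientable $4$-manifold with nonempty, connected boundary. Let $\xi$ be its normal $1$-type, with $K=X$.
\begin{enumerate}[(i)]
\item\label{it:as1} The kernel of $\iota$ is $2\Z$.
\item\label{it:as2} Let $s$ be a $\xi$-structure on the double $DX=\partial(X\times I)$ whose underlying map is the projection to $X$. If $[DX,s]\in\im\iota$, then $[DX,s]=0$.
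\end{enumerate}
\end{proposition}

\begin{proof}
As $\partial X\neq\emptyset$, the space $X$ has the homotopy type of a $3$-complex. The Wu class $v_3\in H^3(X;\Z/2)$ vanishes, because $\Sq^3$ is zero on $H^1(X,\partial X;\Z/2)$. By Wu's formula and the Whitney sum formula,
\[0=v_3=w_1(TX)\,w_2(TX)=w_1(w_2+w_1^2).\]
So \eqref{it:as1} follows from Theorem~\ref{thm:KP}~\eqref{it:KP1} and~\eqref{it:KP3}.

For \eqref{it:as2}, note that a $\xi$-structure on $M$ with underlying map $f\colon M\to X$ amounts to a spin structure on $\nu_M\oplus f^*TX$. Let $\gamma$ be an oriented, embedded circle in the interior of $X$. For a closed $4$-manifold $M$, make $f$ transverse to $\gamma$. The stable normal bundle of the $1$-manifold $f^{-1}(\gamma)$ is the restriction of $\nu_M\oplus f^*TX$, so it inherits a spin structure. The same applies to bordisms, and we obtain a homomorphism
\[e_\gamma\colon\Omega_4(\xi)\longrightarrow\Omega_1^{\Spin}\cong\Z/2.\]
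It vanishes on $\im\iota$, since a constant map can be chosen to miss $\gamma$.

By Remark~\ref{rem:twist}, $s$ differs by some $(\varepsilon,y)$ from a structure that extends over $X\times I$. The class $\varepsilon$ also extends, so we may assume it is zero. The preimage of $\gamma$ in $DX$ consists of one circle $\gamma_1,\gamma_2$ in each half, and therefore
\[0=e_\gamma[DX,s]=y(\gamma_1)+y(\gamma_2).\]
This holds for every $\gamma$, so $y$ has the same restriction to both halves. Since $\partial X$ is connected, a class in $H^1(DX;\Z/2)$ is determined by these restrictions. Thus $y$ is pulled back from $X$, and $s$ extends over $X\times I$.
\end{proof}

\section{Hyperbolised fillings}\label{sec:hyp}

We use hyperbolisation in the following form.

\begin{theorem}[Gromov, Davis--Januszkiewicz, Davis--Januszkiewicz--Weinberger]\label{thm:hyp}
Let $W$ be a compact, connected PL $4$-manifold. There is a compact, connected PL $4$-manifold $H$ with $\partial H=\partial W$, which is orientable if $W$ is, with the following property. The space $Q$ obtained by coning off each boundary component of $H$ is a finite, nonpositively curved cube complex, and the cone points are vertices.
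\end{theorem}

One obtains $Q$ by coning off the boundary components of $W$, triangulating, and applying Gromov's hyperbolisation \cite{Gro}, \cite[\S4c]{DJ}. This procedure gives a cube complex \cite[\S7]{CD}, preserves orientability and the PL types of links, and has one point over each vertex of the triangulation. See \cite{DJW} for the relative construction, and \cite[\S2]{DFL} for a summary of these properties.

\begin{definition}
Let $Y$ be a closed, connected $3$-manifold, and let $Z$ be a compact, simply connected $4$-manifold with nonempty, connected boundary $L$. Every closed $3$-manifold bounds, and does so orientably if it is orientable. So we may choose $H$ as in Theorem~\ref{thm:hyp} with $\partial H=Y\sqcup L$, and with $H$ orientable if $Y$ is. We fix one such choice for each pair $(Y,L)$, and define the filling
\[X(Y,Z):=H\cup_LZ.\]
\end{definition}

Write $X=X(Y,Z)$. In $\wt Q$, delete the small open cones on $Y$ and replace the small cones on $L$ by copies of $Z$. The result is a regular cover $\ol X\to X$ with deck group $\pi_1(Q)$. Each component of $\partial\ol X$ maps diffeomorphically to $Y$.

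A \emph{block} will mean a copy of $D^4$, $Z$, or $Y\times I$. Its \emph{inner boundary} is $S^3$, $L$, or $Y\times\{1\}$ respectively. The following is the cubical version of an argument of Davis for reflection groups \cite{Dav}.

\begin{lemma}\label{lem:blocks}
The manifold $\ol X$ is exhausted by compact submanifolds $\ol X_0\subset\ol X_1\subset\cdots$, where $\ol X_0$ is a block, and $\ol X_n$ is obtained from $\ol X_{n-1}$ by attaching a block along a $3$-ball in its inner boundary. The components of $\partial \ol X$ are the copies of $Y\times\{0\}$.
\end{lemma}

\begin{proof}
For a vertex $v$ of the CAT(0) cube complex $\wt Q$, let $D_v$ be its closed star in the barycentric subdivision. This is a cone on the link of $v$, which is a closed PL $3$-manifold. We take the small cones inside these stars, so that $D_v$ turns into a block in $\ol X$. Each edge $vu$ gives a \emph{facet} $D_v\cap D_u$. It is the closed star of the corresponding vertex in the barycentric subdivision of the link.

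List the vertices $v_0,v_1,\dots$ in order of nondecreasing distance from $v_0$ in the $1$-skeleton, and let $\ol X_n$ be the union of the blocks of $v_0,\dots,v_n$. Fix $v=v_n$ with $n\geq1$, and call an edge at $v$ \emph{descending} if it leads closer to $v_0$. In a CAT(0) cube complex the descending edges at $v$ span a cube, and so they form a simplex $\sigma$ of the link.

Suppose that $u$ precedes $v$ and that $D_u$ meets $D_v$. Then $u$ and $v$ are opposite vertices of a cube, and $D_u\cap D_v$ lies in the facet of each edge of this cube at $v$. One of these edges is descending, since otherwise $u$ would be farther from $v_0$ than $v$ is. It follows that $D_v$ meets the union of its predecessors exactly in the union of the facets of the descending edges. This union is a regular neighbourhood of $\sigma$ in a closed PL $3$-manifold, and so it is a $3$-ball.
\end{proof}

The part of $\partial\ol X_n$ not in $\partial\ol X$ is the connected sum of the inner boundaries, and in particular is connected. We can therefore slide the attaching balls, and view $\ol X_n$ as a $4$-ball with blocks attached along disjoint $3$-balls. Its universal cover is then a union of copies of $D^4$, $Z$, and $\wt Y\times I$, glued along disjoint $3$-balls in the pattern of a tree. Each $\pi_1(\ol X_n)$ is a free factor of the next, so these universal covers exhaust $\wt X$.

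\begin{corollary}\label{cor:group}
Let $X=X(Y,D^4)$ and let $G=\pi_1(Y)$.
\begin{enumerate}[(i)]
\item\label{it:g1} The map $G\to\pi_1(X)$ is injective. If $G\neq1$, then $G$ is its own normaliser in $\pi_1(X)$.
\item\label{it:g2} Every element of finite order in $\pi_1(X)$ has the same order as some element of $G$.
\item\label{it:g3} The manifold $\wt X$ is spin. If $Y$ is aspherical, then so is $X$.
\end{enumerate}
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:blocks}, $\pi_1(\ol X)$ is the free product of the fundamental groups of the components of $\partial\ol X$. This gives injectivity. Nontrivial factors of a free product are self-normalising and pairwise nonconjugate. So if $G\neq1$, distinct components of $\partial\wt X$ have distinct stabilisers in $\pi_1(\ol X)$. These are also their stabilisers in $\pi_1(X)$, which proves \eqref{it:g1}.

The group $\pi_1(Q)$ is torsion free, because $Q$ is a finite aspherical complex. Hence an element of finite order lies in $\pi_1(\ol X)$, where it is conjugate into a free factor. This proves \eqref{it:g2}. Finally, \eqref{it:g3} follows from the description of $\wt X$ above, since $\wt Y$ is parallelisable, and is contractible if $Y$ is aspherical.
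\end{proof}

\begin{corollary}\label{cor:embed}
Let $X=X(Y,Z)$. Orient $\wt X$, and give each lift of $Z$ the induced orientation.
\begin{enumerate}[(i)]
\item\label{it:e1} The group $H_2(\wt X;\Z)$ is the direct sum of $H_2(\partial\wt X;\Z)$ and the second homology groups of the lifts of $Z$.
\item\label{it:e2} Let $S$ be a closed, connected, oriented surface, smoothly embedded in the interior of $\wt X$. There are lifts $Z_1,\dots,Z_m$ of $Z$, including all those in which $[S]$ has a nonzero component, with the following property. If $a_j\in H_2(Z_j;\Z)$ are the components of $[S]$, then $S$ embeds smoothly in $Z_1\natural\cdots\natural Z_m$ in the class $\sum_ja_j$, with the same self-intersection number as in $\wt X$.
\end{enumerate}
\end{corollary}

\begin{proof}
Part \eqref{it:e1} follows from the Mayer--Vietoris sequence. For \eqref{it:e2}, the surface $S$ lies in the union of finitely many copies of $D^4$, $Z$, and $\wt Y\times I$ that form a subtree. We can shrink each copy of $\wt Y\times I$ to $R\times I$, where $R\subset\wt Y$ is a compact, connected submanifold of codimension zero, while retaining $S$ and the attaching balls of the subtree.

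Apply the prime decomposition and geometrisation to $Y$, or to its orientation cover. This shows that $R$ lies in a finite connected sum of punctured copies of $S^3$ and $\R^3$, and hence that $R$ embeds in $S^3$. So $R\times I$ embeds in a collar of $D^4$, with $R\times\{1\}\subset\partial D^4$. Enlarge each $R\times I$ to a $4$-ball in this way. The result is a boundary connected sum of $4$-balls and lifts of $Z$. It contains a neighbourhood of $S$, and the components of $[S]$ in the lifts of $Z$ are unchanged.
\end{proof}

\section{Two-sided projective planes rule out stably exotic fillings}\label{sec:RP2}

We prove the `only if' direction of Theorem~\ref{thm:A}; compare \cite{KOPR}.

\begin{proposition}\label{prop:RP2}
If $Y$ contains a two-sided $\RP^2$, then any two homeomorphic fillings $X$ and $X'$ of $Y$ are stably diffeomorphic.
\end{proposition}

\begin{proof}
By \cite{Gom84}, homeomorphic compact, smooth $4$-manifolds become diffeomorphic after adding enough copies of the twisted bundle $S^2\mathbin{\wt\times}S^2$. If the universal cover is not spin, then adding the twisted bundle has the same effect as adding $S^2\times S^2$. So we may assume that $\wt X$ is spin. Let $\xi$ be the normal $1$-type of $X$, with data $(\pi,w_1,w_2)$.

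The projective plane has trivial normal bundle in $X$. Hence $w_1(\nu_X)$ restricts to the generator of $H^1(\RP^2;\Z/2)$, and $w_2(\nu_X)$ restricts to zero. The map $\RP^2\to B\pi$ factors up to homotopy through $\RP^\infty$, and $\RP^2\to\RP^\infty$ is injective on $\Z/2$-cohomology in degrees at most two. So $w_1^3+w_1w_2$ pulls back to the generator of $H^3(\RP^\infty;\Z/2)$. By Theorem~\ref{thm:KP}~\eqref{it:KP1} and~\eqref{it:KP2}, the map $\Omega_4(\xi)\to\Omega_4(\xi^{\Top})$ is injective.

Let $h\colon X\to X'$ be a homeomorphism, which after an isotopy is a diffeomorphism near the boundary. On a smooth manifold, $\xi$-structures and $\xi^{\Top}$-structures are the same thing, so we can pull back a $2$-connected $\xi$-structure along $h$. The closed, smooth $\xi$-manifold $X\cup_h-X'$ bounds $X'\times I$ topologically, and hence is zero in $\Omega_4(\xi)$. Kreck's theorem \cite[Theorem~2]{Kre99} says that in this situation $h|_{\partial X}$ extends to a diffeomorphism $X\#k(S^2\times S^2)\to X'\#k'(S^2\times S^2)$ for some $k,k'$. Comparing Euler characteristics gives $k=k'$.
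\end{proof}

\section{Controlling diffeomorphisms}\label{sec:control}

The first lemma will let us replace $Y$ by its irreducible summands. It is a version of the theorem of Laudenbach--Po\'enaru \cite{LP}, and its proof follows the usual proof that prime decompositions are unique. We include it because we need the nonorientable case.

\begin{lemma}\label{lem:C}
Let $Y$ be a closed, connected $3$-manifold. There is a cobordism $C$ from $Y$ to a possibly empty union $P=P_1\sqcup\dots\sqcup P_n$ of irreducible $3$-manifolds other than $S^3$, such that $C$ is obtained from $Y\times I$ by attaching $3$- and $4$-handles, and every self-diffeomorphism of $Y$ extends over $C$.
\end{lemma}

\begin{proof}
Call a finite system $\mathcal S$ of disjoint $2$-spheres in $Y$ \emph{complete} if surgery on it gives a union of irreducible manifolds. Complete systems exist by Kneser's theorem, and a system containing a complete one is complete. Form $C(\mathcal S)$ by attaching $3$-handles to $Y\times I$ along $\mathcal S\times\{1\}$, and then capping each $S^3$ in the upper boundary with a $4$-handle. A diffeomorphism $\varphi$ of $Y$ extends to a diffeomorphism $C(\mathcal S)\to C(\varphi\mathcal S)$. So it suffices to show that, up to diffeomorphism relative to $Y$, the manifold $C(\mathcal S)$ does not depend on $\mathcal S$.

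Suppose that we add one sphere to a complete system. This sphere bounds a ball in the surgered manifold. It therefore contributes a $3$-handle and a $4$-handle that cancel, and $C(\mathcal S)$ is unchanged.

Now let $\mathcal S$ and $\mathcal S'$ be complete and transverse. If they are disjoint, compare both with their union. If not, choose an innermost disc in $\mathcal S'$, with boundary on $\Sigma\in\mathcal S$. Compressing a parallel copy of $\Sigma$ along this disc gives spheres $\Sigma_1$ and $\Sigma_2$, disjoint from $\mathcal S$, such that $\Sigma\cup\Sigma_1\cup\Sigma_2$ bounds a punctured $S^3$. Hence both $\mathcal S\cup\{\Sigma_1,\Sigma_2\}$ and the system obtained from it by deleting $\Sigma$ are complete. The latter gives the same cobordism as $\mathcal S$, and it meets $\mathcal S'$ in fewer circles. We conclude by induction.
\end{proof}

The second lemma deals with automorphisms of the fundamental group. The use of torsion to constrain automorphisms is in the spirit of Miller--Schupp \cite{MS}.

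\begin{lemma}\label{lem:rigid}
Let $\Gamma'$ be a finitely presented group in which only finitely many primes occur as orders of elements, and let $\Gamma=\Gamma'*\langle t\rangle$ with $t$ of infinite order. There is a group $\pi\supset\Gamma$ with a retraction $r\colon\pi\to\Gamma$ such that:
\begin{enumerate}[(i)]
\item\label{it:r1} $\pi$ is obtained from $\Gamma$ by adding finitely many generators and relations, and the new generators have odd order and lie in $\ker r$;
\item\label{it:r2} for every automorphism $\alpha$ of $\pi$, the homomorphisms $r\circ\alpha$ and $r$ are conjugate by an element of $\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g_1=1,g_2,\dots,g_m$ generate $\Gamma'$, and put $h_j=g_jt$. Let $A_0=\Gamma'$, and let $A_j=\langle h_j\rangle\cong\Z$ for $j\geq1$. Choose distinct primes $p_0,\dots,p_m>3$ that are not orders of elements of $\Gamma$. Define
\[E_0=\Z/p_0\times A_0,\qquad E_j=\Z/p_j\rtimes A_j\quad(j\geq1),\]
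where $h_j$ acts by multiplication by $2$. Form $\pi$ by amalgamating each $E_j$ with $\Gamma$ along $A_j$, and let $r$ be the retraction that kills the groups $\Z/p_j$. Then \eqref{it:r1} holds.

Consider the action of $\pi$ on its Bass--Serre tree. A subgroup of order $p_j$ fixes a vertex, and so is conjugate to $\Z/p_j\subset E_j$. The group $\Z/p_j$ fixes no edge, so its fixed vertex is unique and its normaliser is $E_j$. Consequently an automorphism $\alpha$ preserves the conjugacy class of each $\Z/p_j$ and of each $E_j$. In particular it preserves $\ker r$, and induces an automorphism $\beta$ of $\Gamma$ with $\beta\circ r=r\circ\alpha$. We must show that $\beta$ is inner.

For $j\geq1$, an automorphism of $E_j$ sends $h_j$ into $(\Z/p_j)h_j^{\pm1}$, to an element that again acts on $\Z/p_j$ by multiplication by $2$. The sign is positive because $2\neq2^{-1}$ modulo $p_j$. Thus $\beta(h_j)$ is conjugate to $h_j$. Also $\beta(\Gamma')$ is conjugate to $\Gamma'$, and after composing with an inner automorphism we may assume that $\beta(\Gamma')=\Gamma'$.

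Since $h_1=t$, we can write $\beta(t)=gutu^{-1}g^{-1}$. Here $g\in\Gamma'$, and $u$ is either trivial or a reduced word whose first syllable is in $\langle t\rangle$ and whose last syllable is in $\Gamma'$. In the second case, every element of $\langle\Gamma',utu^{-1}\rangle$ outside $\Gamma'$ has at least five syllables. This subgroup then misses $t$, contradicting the surjectivity of $\beta$. So $u=1$, and after conjugating by $g$ we have both $\beta(t)=t$ and $\beta(\Gamma')=\Gamma'$.

Finally, $\beta(g_j)t$ is conjugate to $g_jt$. Conjugate cyclically reduced words with two syllables are cyclic permutations of one another. Hence $\beta(g_j)=g_j$ for every $j$, and $\beta$ is the identity.
\end{proof}

\section{Constructing stably exotic fillings}\label{sec:A}

Throughout this section $Y$ contains no two-sided $\RP^2$. Let $C$ and $P=P_1\sqcup\dots\sqcup P_n$ be as in Lemma~\ref{lem:C}, and put $G_i=\pi_1(P_i)$. A two-sided $\RP^2$ in $P_i$ could be moved off the surgery balls and into $Y$, so there is none. Therefore $G_i$ is nontrivial, and is either finite or torsion free. If $P_i$ is nonorientable, then $H_1(P_i;\Z)$ is infinite, so $P_i$ is sufficiently large and aspherical. The following theorem then applies to it.

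\begin{theorem}[Hatcher \cite{Hat76,Hat83}, Ivanov \cite{Iva}]\label{thm:hatcher}
For a closed, irreducible, sufficiently large $3$-manifold containing no two-sided $\RP^2$, the inclusion of the diffeomorphism group into the space of homotopy self-equivalences is a weak homotopy equivalence.
\end{theorem}

We now build the filling. Let $X_i=X(P_i,D^4)$ and $\pi_i=\pi_1(X_i)$, and define
\[X^\circ=\Big(C\cup_P\bigsqcup_{i=1}^nX_i\Big)\#T^4\#(S^1\mathbin{\wt\times}S^3).\]
This is a nonorientable filling of $Y$. Seen from $P$, the cobordism $C$ has only $0$- and $1$-handles. So the universal cover of $X^\circ$ is spin, by Corollary~\ref{cor:group}~\eqref{it:g3}, and its fundamental group is
\[\Gamma=\pi_1*\dots*\pi_n*\Z^4*F*\langle t\rangle.\]
Here $F$ is a finitely generated free group and $t$ comes from $S^1\mathbin{\wt\times}S^3$.

Let $\xi$ be the normal $1$-type of $X^\circ$. As a model $K$ for $B\Gamma$ we take the wedge of $K_0=T^4$, the spaces $K_i=B\pi_i$, and some circles. When $P_i$ is nonorientable we take $K_i=X_i$, as Corollary~\ref{cor:group}~\eqref{it:g3} allows. Choose a $\xi$-structure $s$ on $X^\circ$ that induces the identity on $\Gamma$. After a homotopy, its underlying map sends each $X_i$ to $K_i$ by the classifying map, which is the identity when $P_i$ is nonorientable. We arrange likewise that it is the inclusion on the punctured $T^4$.

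\begin{lemma}\label{lem:nonzero}
We have $[K3]\neq0\in\Omega_4(\xi)$.
\end{lemma}

\begin{proof}
On a wedge summand where $w_1=0$, the kernel of $\iota_\lambda$ is zero. The other summands are nonorientable manifolds $X_i$ and circles. For these the kernel is $2\Z$, by Proposition~\ref{prop:aspherical}~\eqref{it:as1} and Theorem~\ref{thm:KP} respectively. Now apply Lemma~\ref{lem:wedge}~\eqref{it:w2}.
\end{proof}

By Corollary~\ref{cor:group}~\eqref{it:g2}, Lemma~\ref{lem:rigid} applies to $\Gamma$. Let $r\colon\pi\to\Gamma$ be the resulting retraction. For each new generator of $\pi$, take the connected sum of $X^\circ$ with a copy of $S^1\times S^3$ that is mapped trivially to $K$. The new relators are represented by disjoint circles in the interior. These are null-homotopic in $K$, and hence in $B$, so we can perform surgery on them compatibly with the $\xi$-structure \cite[Lemma~2]{Kre99}.

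We obtain a nonorientable filling $X$ of $Y$ with $\pi_1(X)=\pi$. It has a $\xi$-structure $s$ whose underlying map induces $r$, and it is $\xi$-bordant to $X^\circ$ relative to the boundary. Together with Proposition~\ref{prop:RP2}, the next result proves Theorem~\ref{thm:A}.

\begin{theorem}
The fillings $X\#K3$ and $X\#11(S^2\times S^2)$ are stably exotic.
\end{theorem}

\begin{proof}
The homeomorphism is Kreck's \cite{Kre84}. By Freedman's classification \cite{Fre}, $K3$ is homeomorphic to $E_8\#E_8\#3(S^2\times S^2)$. Moving one copy of $E_8$ around an orientation-reversing loop in the interior of $X$ turns it into $-E_8$, and $E_8\#-E_8$ is homeomorphic to $8(S^2\times S^2)$.

Suppose for a contradiction that the two fillings become diffeomorphic after $k$ stabilisations. Glue on a second copy of $C$, carrying the mirror image of the $\xi$-structure on $C\subset X^\circ$, to form
\[M=X\cup_Y-C.\]
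Then $\partial M=P$ and $\pi_1(M)=\pi$. Put
\[M_1=M\#K3\#k(S^2\times S^2),\qquad M_2=M\#(11+k)(S^2\times S^2),\]
with their induced $\xi$-structures $s_1$ and $s_2$. By Lemma~\ref{lem:C}, the supposed diffeomorphism extends to a diffeomorphism $\Phi\colon M_1\to M_2$. Let $\varphi=\Phi|_P$.

The manifold $C\times I$ is a $\xi$-bordism relative to the boundary from $C\cup_Y-C$ to $P\times I$. Moreover $S^1\mathbin{\wt\times}S^3$ and $S^2\times S^2$ bound. So if we set
\[V=X_1\sqcup\dots\sqcup X_n\sqcup T^4,\]
then $M_2$ is $\xi$-bordant to $V$, and $M_1$ is $\xi$-bordant to $V\sqcup K3$, both relative to $P$.

By Lemma~\ref{lem:rigid}~\eqref{it:r2} and the asphericity of $K$, the structures $s_1$ and $\Phi^*s_2$ have homotopic underlying maps. By Lemma~\ref{lem:rigid}~\eqref{it:r1}, the map $H^1(K;\Z/2)\to H^1(M_1;\Z/2)$ is an isomorphism. Remark~\ref{rem:twist} therefore gives an element
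\[a=(\varepsilon,y)\in H^0(K;\Z/2)\times H^1(K;\Z/2)\]
and a homotopy of $\xi$-structures from $a\cdot s_1$ to $\Phi^*s_2$.

Glue $(M_1,a\cdot s_1)$ to $-(M_2,s_2)$ along $\varphi$, inserting a collar $P\times I$ that carries the restriction of this homotopy. The resulting closed $\xi$-manifold bounds $M_1\times I$. Now replace $M_1$ by $V\sqcup K3$ and $M_2$ by $V$, using the bordisms above, with $a$ applied to the first of them. We find that
\begin{equation}\label{eq:glued}
\big[(V,a\cdot s)\cup(P\times I)\cup_\varphi-(V,s)\big]=\pm[K3]\in\Omega_4(\xi).
\end{equation}

\begin{claim}
The diffeomorphism $\varphi$ preserves each $P_i$. The underlying map $P_i\times I\to K$ can be deformed into $K_i$, relative to $P_i\times\partial I$. If $P_i$ is nonorientable, it can even be deformed into $P_i\subset K_i$.
\end{claim}

If $\varphi(P_i)=P_j$, then the collar shows that $G_i$ and $G_j$ are conjugate in $\Gamma$. They are nontrivial subgroups of the free factors $\pi_i$ and $\pi_j$, so $i=j$. Take the image in $K$ of an arc $\{p\}\times I$, and close it up with the image of a path in $P_i$ from $\varphi(p)$ to $p$. The resulting element of $\Gamma$ normalises $G_i$. It lies in $\pi_i$, since free factors are malnormal, and then it lies in $G_i$ by Corollary~\ref{cor:group}~\eqref{it:g1}. Thus the arc can be deformed as required.

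The remaining obstructions lie in $\pi_q(K,K_i)$, or in $\pi_q(K,P_i)$ in the nonorientable case, for $q\geq2$. These groups vanish, because the spaces are aspherical and the inclusions are injective on fundamental groups. This proves the claim.

By the claim, the left hand side of \eqref{eq:glued} is the sum of the images of classes $x_i\in\Omega_4(\xi_i)$, namely
\[x_0=[T^4,a\cdot s]-[T^4,s],\qquad x_i=[D_i]\quad(1\leq i\leq n),\]
where $D_i=X_i\cup(P_i\times I)\cup_\varphi-X_i$. By Lemma~\ref{lem:wedge}~\eqref{it:w1}, each $x_i$ lies in $\im\iota_i$. We show that each of them is zero.

Since $x_0\in\im\iota_0$, its image in $H_4(T^4;\Z)$ vanishes. So $a\cdot s$ and $s$ give the same orientation of $T^4$, which means that $\varepsilon=0$. Also $x_0$ is a multiple of $[K3]$ with signature zero, so $x_0=0$.

Next suppose that $P_i$ is orientable, so that $X_i$ is too. Because $\varepsilon=0$, the two copies of $X_i$ in the oriented manifold $D_i$ have opposite orientations. By Novikov additivity $D_i$ has signature zero, and again $x_i=0$.

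Finally suppose that $P_i$ is nonorientable. By the claim, the map on the collar is a homotopy in $P_i$ from the identity to $\varphi$. By Theorem~\ref{thm:hatcher} we can deform it, relative to its ends, to an isotopy $\varphi_\tau$. The diffeomorphism $(p,\tau)\mapsto(\varphi_\tau(p),\tau)$ of the collar then identifies $D_i$ with $\partial(X_i\times I)$, and identifies the underlying map with the projection to $X_i$. So $x_i=0$ by Proposition~\ref{prop:aspherical}~\eqref{it:as2}.

Equation \eqref{eq:glued} now says that $[K3]=0\in\Omega_4(\xi)$, which contradicts Lemma~\ref{lem:nonzero}.
\end{proof}

\section{Constructing exotic fillings}\label{sec:B}

We will use the following facts about the Seiberg--Witten invariant $\SW_E$ of a closed, oriented $4$-manifold $E$ with $b_2^+(E)>1$. We regard basic classes as elements of $H_2(E;\Z)$.

\begin{enumerate}[(a)]
\item\label{it:sw1} If $S\subset E$ is an embedded, connected, oriented surface of genus $g\geq1$ with $S\cdot S>0$, then $2g-2\geq S\cdot S+|b\cdot S|$ for every basic class $b$ \cite[Theorem~2.4.8]{GS}. By adding a trivial handle, we see that $2g\geq|b\cdot S|$ holds for all $g\geq0$.
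\item\label{it:sw2} If $E$ contains an embedded sphere of self-intersection zero whose homology class has infinite order, then $\SW_E=0$ \cite{FS95}.
\item\label{it:sw3} Suppose that $T\subset E$ is a regular fibre in a cusp neighbourhood, and that $E$ and $E\setminus T$ are simply connected. Knot surgery on $T$ using a knot $J$ preserves the homeomorphism type of $E$. It multiplies $\SW_E\in\Z[H_2(E;\Z)]$ by the symmetrised Alexander polynomial $\Delta_J(e^{2[T]})$ \cite{FS98}.
\item\label{it:sw4} Every compact Stein surface embeds in a closed K\"ahler surface $E$ with $b_2^+(E)>1$ \cite{LM}. Such a surface has $\SW_E\neq0$, and this persists after connected sum with homotopy $4$-spheres \cite{KMT}.
\end{enumerate}

\subsection{Orientable \texorpdfstring{$3$}{3}-manifolds}

Let $N$ be Gompf's nucleus of the $K3$ surface \cite{Gom91}, a regular neighbourhood of a cusp fibre and a section. Its boundary is a homology sphere and its intersection form is hyperbolic. If $T\subset N$ is a regular fibre, then $N$ and $N\setminus T$ are simply connected.

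For $d\geq1$, let $N_d$ be the result of knot surgery on $T$ using the $(2,2d+1)$ torus knot, whose symmetrised Alexander polynomial has degree $d$. Then $N_d$ is simply connected with hyperbolic intersection form. By \cite{Fre,Boy}, it is homeomorphic to $N$ relative to the boundary. A parallel copy of $T$ represents a primitive class of square zero in $H_2(N_d;\Z)\cong\Z^2$. Every class orthogonal to $[T]$ is therefore a multiple of $[T]$, and has square zero.

The $K3$ surface contains three disjoint nuclei \cite{GM}. Taking fibre sums along fibres in the first of them shows that the elliptic surface $E(2m)$ contains $2m$ disjoint copies of $N$. It is simply connected, has $b_2^+>1$, and has nonzero Seiberg--Witten invariant.

\begin{proof}[Proof of Theorem~\ref{thm:B}~\eqref{it:B1}]
The fillings $X_d=X(Y,N_d)$ are orientable, and are all homeomorphic relative to $Y$. Orient $X_d$ compatibly with $N_d$.

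For an oriented $4$-manifold $X$, consider the closed, connected, oriented surfaces $S$, smoothly embedded in the interior, such that $S\cdot S>0$ and $\pi_1(S)\to\pi_1(X)$ is trivial. Let $g(X)$ be the least genus of such a surface. This is an invariant of orientation-preserving diffeomorphism. The number $g(X_d)$ is finite, since $N_d$ contains such surfaces. We will show that $g(X_d)\geq d$.

Let $S\subset X_d$ be such a surface, of genus $g$. It lifts to $\wt X_d$, where every lift of $N_d$ has its standard orientation. By Corollary~\ref{cor:embed}~\eqref{it:e2}, $S$ embeds in a boundary connected sum of $m$ copies of $N_d$, in a class $\sum_ja_j$ with $\sum_ja_j\cdot a_j=S\cdot S>0$. Let $T_j$ be the fibre in the $j$th copy. For some index $l$ we have $a_l\cdot a_l>0$, and hence $T_l\cdot S\neq0$.

Let $E$ be obtained from $E(2m)$ by performing our knot surgery in $m$ disjoint nuclei. Joining these nuclei by arcs embeds the boundary connected sum, and therefore $S$, in $E$. By \eqref{it:sw3},
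\[\SW_E=\SW_{E(2m)}\cdot\prod_{j=1}^m\Delta(e^{2[T_j]}),\]
where $\Delta$ is the polynomial of the torus knot.

Grade the ring $\Z[H_2(E;\Z)]$ by giving $e^b$ the degree $b\cdot S$. This ring is an integral domain, so the difference between the highest and lowest degrees of a nonzero element is additive under products. For $\Delta(e^{2[T_l]})$ the difference is $4d\,|T_l\cdot S|\geq4d$. Hence some basic class $b$ of $E$ satisfies $|b\cdot S|\geq2d$, and \eqref{it:sw1} gives $g\geq d$.

It follows that the $X_d$ realise infinitely many oriented diffeomorphism types. A connected manifold has at most two orientations, so they realise infinitely many diffeomorphism types.
\end{proof}

\subsection{Arbitrary \texorpdfstring{$3$}{3}-manifolds}

If $Y$ is nonorientable, then some deck transformations reverse orientation, and $\wt X$ contains both $Z$ and $-Z$. We therefore use a piece that embeds in a homotopy sphere, so that unwanted copies of it do no harm in either orientation. Pairs like the one in the next lemma appear in the work of Akbulut--Yasui \cite{AY} and Hayden--Piccirillo \cite{HP}.

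\begin{lemma}\label{lem:pair}
There are compact, simply connected $4$-manifolds $Z$ and $Z'$ with the same connected boundary, which are homeomorphic relative to the boundary, have $H_2\cong\Z$ and zero intersection form, and satisfy the following.
\begin{enumerate}[(i)]
\item A smoothly embedded sphere generates $H_2(Z';\Z)$.
\item The manifold $Z$ embeds in a homotopy $4$-sphere.
\item The manifold $Z$ embeds in a closed K\"ahler surface $E$ with $b_2^+(E)>1$, in such a way that $H_2(Z;\Z)\to H_2(E;\Z)$ is injective.
\end{enumerate}
\end{lemma}

\begin{proof}
The Akbulut cork is a contractible Stein surface $A$. By \cite{AM}, its boundary contains a Legendrian knot $\gamma$ with Thurston--Bennequin number $0$, whose image under the cork involution bounds a smooth disc in $A$. In other words, $\gamma$ bounds a smooth disc in a contractible manifold $A'$ with $\partial A'=\partial A$. By \cite{Fre}, $A$ and $A'$ are homeomorphic relative to the boundary.

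Let $Z$ and $Z'$ be obtained from $A\natural A$ and $A'\natural A'$ by attaching a $0$-framed $2$-handle along $\gamma\#\gamma$. This knot bounds a disc in $A'\natural A'$. The disc and the core of the handle form the sphere in (i). The union of $A\natural A$ with a neighbourhood of the disc is a copy of $Z$ in the homotopy sphere $(A\natural A)\cup-(A'\natural A')$, which gives (ii).

The Legendrian connected sum $\gamma\#\gamma$ has Thurston--Bennequin number $0+0+1=1$. So $Z$ is Stein, by Eliashberg's theorem on handle attachment \cite[Chapter~11]{GS}. Attach one more Stein $2$-handle, along a Legendrian meridian of $\gamma\#\gamma$. This creates a homology class that meets the generator of $H_2(Z;\Z)$ once. Applying \eqref{it:sw4} to the enlarged Stein surface gives (iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}~\eqref{it:B2}]
Let $Z$ and $Z'$ be as in Lemma~\ref{lem:pair}. The fillings $X=X(Y,Z)$ and $X'=X(Y,Z')$ are homeomorphic relative to $Y$. By Corollary~\ref{cor:embed}~\eqref{it:e1}, $\wt X'$ contains a smoothly embedded sphere whose class does not come from $H_2(\partial\wt X';\Z)$. A diffeomorphism $X'\to X$ would lift to the universal covers and give such a sphere $S$ in $\wt X$.

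The class $[S]$ would then have a nonzero component in some lift $Z_1$ of $Z$. Orient $\wt X$ so that $Z_1$ has its Stein orientation. By Corollary~\ref{cor:embed}~\eqref{it:e2}, $S$ embeds in $Z_1\natural\cdots\natural Z_m$, where each $Z_j$ is a copy of $Z$ or of $-Z$, and its component in $H_2(Z_1;\Z)$ is still nonzero. Its self-intersection number is zero, since the intersection form of $Z$ vanishes.

Embed $Z_1$ in the K\"ahler surface $E$ of Lemma~\ref{lem:pair}, and embed each other $Z_j$ in a suitably oriented homotopy sphere $\Sigma_j$. Then $S$ embeds in $E\#\Sigma_2\#\cdots\#\Sigma_m$, with self-intersection zero and with homology class of infinite order. By \eqref{it:sw2} the Seiberg--Witten invariant of this manifold vanishes, contradicting \eqref{it:sw4}. So $X$ and $X'$ are not diffeomorphic.
\end{proof}

\end{document}
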